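\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb,mathtools}
\usepackage{hyperref}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\M}{\mathcal M}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\one}{\mathbf 1}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{remark}{Remark}[section]

\begin{document}

\title[Carleson's problem on the circle and on spheres]{Failure of Carleson's theorem on the circle and convergence below $H^{1/2}$ on spheres}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that Carleson's $H^{1/4}$ convergence theorem for the Schr\"odinger equation on the line is false on the circle. There is a continuous function in $H^{1/4}(\T)$ whose evolution is unbounded at every point along one sequence of times tending to zero. Additional logarithmic regularity does not help, since the maximal operator at frequency $N$ has norm at least $N^{1/4}\exp(c(\log N)^{1/3}/\log\log N)$. We also prove almost everywhere convergence for $s>\frac12-\frac1{16(d+1)^4}$ on the sphere $\mathbb S^d$, and on every Zoll manifold of dimension $d\ge2$. Thus the exponent $1/2$, which is sharp on $\T^2$, is not sharp on $\mathbb S^2$. The critical exponents of these two problems remain undetermined.
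\end{abstract}

\maketitle

\section{Introduction}

\subsection{Background and motivations}
Let $e^{it\Delta}f$ be the solution of $i\partial_tu+\Delta u=0$ with initial datum $f$. On the circle $\T\coloneqq\R/2\pi\Z$ it is
\[
 e^{it\Delta}f(x)=\sum_{n\in\Z}\widehat f(n)e^{i(nx-tn^2)}.
\]
Carleson's problem is to find the values of $s$ for which $e^{it\Delta}f\to f$ almost everywhere as $t\to0^+$, for every $f\in H^s$.

On the line the answer is $s\ge1/4$, endpoint included, by Carleson \cite{Carl} and Dahlberg--Kenig \cite{DK}. For $f\in H^{1/4}(\R)$, convergence even holds outside a set of Hausdorff dimension at most $1/2$ \cite{BBCR}. On $\R^d$ with $d\ge2$, Du--Guth--Li \cite{DGL} and Du--Zhang \cite{DZ} proved
\begin{equation}\label{eq:DZ}
 \Big\|\sup_{0<t<1}|e^{it\Delta}f|\Big\|_{L^2(B(0,1))}\lesssim_{d,s}\|f\|_{H^s(\R^d)}
 \qquad\Big(s>\frac d{2(d+1)}\Big),
\end{equation}
and Bourgain \cite{B} showed that the exponent cannot be lowered.

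The periodic problem was expected to have the same answer. For $d\ge2$ this was recently disproved by Cen--Gao--Zhang \cite{CGZ} and by Gottlieb Fenves--Tan \cite{GT}. They showed that the sufficient condition $s>d/(d+2)$ of \cite{CLS,WZ} is sharp on $\T^d$ up to the endpoint. Both papers explain that their constructions give nothing new on the circle.

On the circle, Moyua--Vega \cite{MV} proved that $s>1/3$ is sufficient and that $s\ge1/4$ is necessary. The maximal operator at frequency $N$ is conjectured to have norm $O_\epsilon(N^{1/4+\epsilon})$ from $L^2$ to $L^p$ for $p\le4$. Demeter \cite{Dem} proved the corresponding level set estimate at large heights. Barron \cite{Bar} and Baker \cite{Bak} proved the conjecture for constant coefficients, and for those Baker found that there is no loss at all when $p<4$. It is this range of $p$ that governs convergence. To our knowledge, no example was known that distinguishes the circle from the line in Carleson's problem.

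The round sphere $\mathbb S^d$ is closely related, since its eigenvalues $k(k+d-1)$ also form a quadratic sequence. Only about $N$ distinct eigenvalues occur at frequency $N$, so the Cauchy--Schwarz inequality gives convergence for $s>1/2$. This is due to Wang--Zhang \cite{WZ}. Chen--Duong--Lee--Yan \cite{CDLY} obtained $s>1/3$ for zonal data and showed that $s\ge1/4$ is necessary. For general data the condition $s>1/2$ has not been improved, even on $\mathbb S^2$. See the recent account in \cite{MSSZZ}.

In this paper we prove that neither of the two natural exponents, $1/4$ on the circle and $1/2$ on the sphere, marks the exact boundary of convergence. On the circle the condition $s\ge1/4$ is not sufficient. On spheres the condition $s\ge1/2$ is not necessary.

\subsection{Main results}
For $N\ge3$, put
\[
 L(N)\coloneqq\frac{(\log N)^{1/3}}{\log\log N}.
\]
The function $e^{cL(N)}$ grows faster than every power of $\log N$.

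\begin{theorem}[Everywhere divergence at Carleson's exponent]\label{thm:circle}
There are a constant $c>0$, a continuous function $f$ on $\T$, and a sequence $t_j\to0^+$ such that
\begin{equation}\label{eq:weight}
 \sum_{|n|\ge3}|n|^{1/2}e^{cL(|n|)}|\widehat f(n)|^2<\infty,
\end{equation}
the Fourier series of each $e^{it_j\Delta}f$ converges uniformly, and
\[
 \limsup_{j\to\infty}|e^{it_j\Delta}f(x)|=\infty\qquad\text{for every }x\in\T.
\]
In particular, almost everywhere convergence fails in $H^{1/4}(\T)$.
\end{theorem}

A \emph{Zoll manifold} is a compact Riemannian manifold whose geodesics are all closed with the same least period. Round spheres and projective spaces are examples.

\begin{theorem}[Convergence below $H^{1/2}$]\label{thm:zoll}
Let $\M$ be a Zoll manifold of dimension $d\ge2$, and let
\[
 s>\frac12-\delta_d,\qquad \delta_d\coloneqq\frac1{16(d+1)^4}.
\]
Then
\begin{equation}\label{eq:zoll}
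 \Big\|\sup_{0<t<1}|e^{it\Delta}f|\Big\|_{L^2(\M)}\lesssim_{\M,s}\|f\|_{H^s(\M)},
\end{equation}
and $e^{it\Delta}f\to f$ almost everywhere as $t\to0^+$ for every $f\in H^s(\M)$.
\end{theorem}

\begin{remark}
We do not determine the critical exponent on the circle. Theorem~\ref{thm:circle} is compatible with convergence for every $s>1/4$. It shows that this would be the exact range, and that the factor $N^\epsilon$ in the conjecture cannot be replaced by any power of $\log N$, even in $L^1$. Likewise, $\delta_d$ is small and we do not expect it to be optimal.
\end{remark}

\begin{remark}
The standard torus $\T^2$ and the sphere $\mathbb S^2$ both have a time-periodic evolution, and $s>1/2$ was the known sufficient condition on both. By \cite{CGZ,GT} and Theorem~\ref{thm:zoll}, their critical exponents are different.
\end{remark}

The proof of Theorem~\ref{thm:circle} starts from one residue class modulo $p$, observed at the times $2\pi a/p^2$. This is the one-dimensional factor in the odd-dimensional construction of \cite{CGZ}, and it gives exactly $N^{1/4}$. Focusing this class at a given point determines $a$ only modulo $p$. Our observation is that the unused digit of $a$ can focus about $p^{1/3}$ further classes at the same point. The choice of that digit is in the spirit of the skew progressions of Luc\`a--Rogers \cite{LR}. The gain is a factor $1+cp^{-2/3}$, and the Chinese remainder theorem multiplies these factors.

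For Theorem~\ref{thm:zoll} we widen the spectral projections, which localizes the problem to small and almost flat balls. Weyl's inequality removes pairs of points whose times do not differ by nearly a rational number with small denominator. Such pairs define a graph, as in \cite{Dem}. A trace argument confines us to a bounded neighborhood in this graph. There the rational parts of the times can be factored out, and \eqref{eq:DZ} gives a power saving. High moments of rationals with small denominators also appear, for a different purpose, in Bloom--Maynard \cite{BM}.

\subsection{Organization}
In Section~\ref{sec:circle} we deduce Theorem~\ref{thm:circle} from a lower bound at one frequency scale. Section~\ref{sec:construction} contains the arithmetic construction behind that bound. Theorem~\ref{thm:zoll} is proved in Section~\ref{sec:zoll}, which is independent of the preceding two sections. Section~\ref{sec:supp} gives an upper bound for times with a common denominator and an application to the cubic equation.

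\subsection{Notation}
\begin{itemize}
\item We write $e(y)\coloneqq e^{2\pi iy}$ and $e_q(a)\coloneqq e(a/q)$. The letter $p$ denotes a prime from now on.
\item The circle carries normalized Haar measure. Partial sums are
\[
 S_R(t)f\coloneqq\sum_{|n|\le R}\widehat f(n)e^{i(nx-tn^2)}.
\]
\item $A\lesssim B$ means $A\le CB$ with $C$ independent of the frequency scale, and $A\eqsim B$ means that both inequalities hold. In Section~\ref{sec:zoll} constants may depend on $\M$ and on $\epsilon$.
\item An integral operator and its kernel are denoted by the same letter, and $\|K\|$ is the operator norm on $L^2$.
\end{itemize}

\section{Proof of Theorem \ref{thm:circle}}\label{sec:circle}

The main ingredient is the following estimate, which we prove in Section~\ref{sec:construction}.

\begin{proposition}[A lower bound at every point]\label{prop:lower}
There are a constant $c_0>0$, an unbounded set of integers $N$, and trigonometric polynomials $F_N$ with $\supp\widehat F_N\subseteq[N,2N]$ and $\|F_N\|_2=1$, such that
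\[
 \max_{1\le a\le N}\big|e^{2\pi ia\Delta/N}F_N(x)\big|\ge H_N\coloneqq N^{1/4}e^{c_0L(N)}
 \qquad\text{for every }x\in\T.
\]
\end{proposition}

\begin{proof}[Proof of Theorem \ref{thm:circle}]
We use two standard facts. The equations $n_1+n_2=n_3+n_4$ and $n_1^2+n_2^2=n_3^2+n_4^2$ force $\{n_1,n_2\}=\{n_3,n_4\}$, which gives Zygmund's inequality
\begin{equation}\label{eq:zygmund}
 \frac1{2\pi}\int_0^{2\pi}\|e^{i\theta\Delta}F\|_4^4\dd\theta\le2\|F\|_2^4.
\end{equation}
If $G$ has degree at most $2N$, the bound for the Lebesgue constants and Bernstein's inequality give
\begin{equation}\label{eq:bernstein}
 \sup_R\|S_R(0)G\|_\infty\lesssim N^{1/4}(\log N)\|G\|_4.
\end{equation}

We construct polynomials $g_m$ and finite sets of times $B_m$ by induction on $m\ge1$. Given the previous terms, let
\[
 D_m\coloneqq\{0\}\cup\bigcup_{l<m}B_l,\qquad
 A_m\coloneqq m+1+\sum_{l<m}\|\widehat g_l\|_{\ell^1}.
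\]
Take $N$ from Proposition~\ref{prop:lower}, large in terms of $m$, $A_m$ and $\#D_m$. By \eqref{eq:zygmund}, there is $\theta\in(0,2\pi]$ with
\begin{equation}\label{eq:theta}
 \sum_{t\in D_m}\|e^{i(m^2t-\theta)\Delta}F_N\|_4^4\le2\,\#D_m.
\end{equation}
Define
\[
 g_m(x)\coloneqq\frac{A_m}{H_N}(e^{-i\theta\Delta}F_N)(mx),\qquad
 B_m\coloneqq\Big\{\frac{\theta+2\pi a/N}{m^2}\ \Big|\ 1\le a\le N\Big\}.
\]
Then $B_m\subseteq(0,4\pi/m^2]$ and
\[
 e^{it\Delta}g_m(x)=\frac{A_m}{H_N}(e^{i(m^2t-\theta)\Delta}F_N)(mx).
\]
Proposition~\ref{prop:lower} yields
\begin{equation}\label{eq:large}
 \max_{t\in B_m}|e^{it\Delta}g_m(x)|\ge A_m\qquad(x\in\T).
\end{equation}
For $t\in D_m$, we obtain from \eqref{eq:bernstein} and \eqref{eq:theta} that
\begin{equation}\label{eq:small}
 \sup_R\|S_R(t)g_m\|_\infty\le CA_m(\#D_m)^{1/4}(\log N)e^{-c_0L(N)}\le2^{-m}
\end{equation}
if $N$ is large enough. The function $L$ is eventually increasing, and $L(2mN)/L(N)\to1$ as $N\to\infty$. Hence we may also arrange that
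\begin{equation}\label{eq:norm}
 \sum_{|n|\ge3}|n|^{1/2}e^{c_0L(|n|)}|\widehat g_m(n)|^2
 \le A_m^2(2m)^{1/2}e^{c_0L(2mN)-2c_0L(N)}\le4^{-m}.
\end{equation}
This completes the induction.

Let $f\coloneqq\sum_mg_m$. By \eqref{eq:norm}, it satisfies \eqref{eq:weight} with $c=c_0$. If $t=0$ or $t\in\bigcup_lB_l$, then \eqref{eq:small} holds for all large $m$. By dominated convergence, $S_R(t)f$ converges uniformly to $\sum_me^{it\Delta}g_m$. In particular $f$ is continuous.

Fix $x\in\T$ and $m\ge1$, and choose $t\in B_m$ attaining the maximum in \eqref{eq:large}. Since $B_m\subseteq D_l$ for $l>m$,
\[
 |e^{it\Delta}f(x)|\ge A_m-\sum_{l<m}\|\widehat g_l\|_{\ell^1}-\sum_{l>m}2^{-l}\ge m.
\]
Listing the elements of $B_1,B_2,\ldots$ in turn gives the sequence $t_j$.
\end{proof}

\section{Proof of Proposition \ref{prop:lower}}\label{sec:construction}

For $w\colon\Z/q\Z\to\mathbb C$, write
\[
 U_w(b,a)\coloneqq\sum_{n\bmod q}w(n)e_q(bn-an^2),\qquad
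 \|w\|^2\coloneqq\sum_{n\bmod q}|w(n)|^2.
\]
The next lemma supplies the gain at one prime.

\begin{lemma}[The gain modulo a prime square]\label{lem:local}
Let $p>100$ and $M_p\coloneqq\lfloor(p/100)^{1/3}\rfloor$. There is a function $w_p$ on $\Z/p^2\Z$ with $\|w_p\|^2=p+M_p$ and the following property. For every $b$ there is $a$ such that
\begin{align}
 |U_{w_p}(b,a)|&\ge p+\tfrac45M_p,\label{eq:peak}\\
 |U_{w_p}(b+h,a)|&\le p\one_{p\mid h}+M_p\qquad(h\in\Z).\label{eq:offpeak}
\end{align}
\end{lemma}

\subsection{The product over primes}
\begin{proof}[Proof of Proposition \ref{prop:lower}]
Let $y$ be large. All products below are over the primes $100<p\le y$. Put
\[
 N\coloneqq\prod p^2,\qquad w(n)\coloneqq\prod w_p(n)\quad(n\in\Z/N\Z).
\]
Let $u_p$ be the inverse of $N/p^2$ modulo $p^2$. The Chinese remainder theorem gives
\[
 \|w\|^2=\prod(p+M_p),\qquad U_w(b,a)=\prod U_{w_p}(u_pb,u_pa).
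\]
Given $b\in\Z$, we can therefore choose $a=a(b)\in\{1,\ldots,N\}$ so that Lemma~\ref{lem:local} applies to every factor. Since $(p+\frac45M)^2\ge(p+M)(p+\frac35M)$, it follows from \eqref{eq:peak} that
\begin{equation}\label{eq:product}
 \frac{|U_w(b,a)|^2}{\|w\|^2}\ge N^{1/2}\prod\Big(1+\frac{3M_p}{5p}\Big)\ge N^{1/2}e^{c_1L(N)}
\end{equation}
with $c_1>0$. The last step uses Chebyshev's estimates in the form
\[
 \log N\eqsim y,\qquad\sum_{100<p\le y}p^{-2/3}\gtrsim\frac{y^{1/3}}{\log y}.
\]

The values at nearby points are much smaller. By \eqref{eq:peak} and \eqref{eq:offpeak}, replacing $b$ with $b+h$ multiplies the modulus of the factor at $p$ by at most $p^{-2/3}$ if $p\nmid h$, and by at most $2\le p^{1/3}$ if $p\mid h$. Thus, for $h\ne0$,
\begin{equation}\label{eq:neighbors}
 \frac{|U_w(b+h,a)|}{|U_w(b,a)|}\le N^{-1/3}\prod_{p\mid h}p\le N^{-1/3}|h|.
\end{equation}

We now pass to the circle. Fix a nonzero smooth function $0\le\varphi\le1$ supported in $[5/4,7/4]$, and let $\Phi(z)\coloneqq\int\varphi(\xi)e(\xi z)\dd\xi$. This is a Schwartz function. For $|z|\le1/2$,
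\[
 |\Phi(z)|\ge\int\varphi(\xi)\cos\big(2\pi(\xi-\tfrac32)z\big)\dd\xi\gtrsim1.
\]
Define
\[
 G(x)\coloneqq\sum_{n\in\Z}\varphi(n/N)w(n)e^{inx}.
\]
Its frequencies lie in $[N,2N)$, so $\|G\|_2\le\|w\|$. Fourier inversion modulo $N$ gives
\[
 w(n)e_N(-an^2)=\frac1N\sum_{b'\bmod N}U_w(b',a)e_N(-b'n).
\]
Inserting this and applying Poisson summation in $n$, we obtain
\[
 e^{2\pi ia\Delta/N}G(2\pi z/N)=\sum_{b'\in\Z}U_w(b',a)\Phi(z-b')\qquad(z\in\R).
\]
Given $z$, take an integer $b$ with $|z-b|\le1/2$ and let $a=a(b)$. By \eqref{eq:neighbors},
\[
 \big|e^{2\pi ia\Delta/N}G(2\pi z/N)\big|\ge|U_w(b,a)|\big(|\Phi(z-b)|-CN^{-1/3}\big)\gtrsim|U_w(b,a)|.
\]
By \eqref{eq:product}, the polynomial $F_N\coloneqq G/\|G\|_2$ has the required properties with $c_0=c_1/3$ once $y$ is large.
\end{proof}

\subsection{The construction at one prime}
\begin{proof}[Proof of Lemma \ref{lem:local}]
Write $M=M_p$ and $\ell\coloneqq10M^2$. Then $M\ge1$ and
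\begin{equation}\label{eq:parameters}
 \frac{\ell M}p\le\frac1{10},\qquad\frac{M^2}\ell=\frac1{10}.
\end{equation}
In particular $p\nmid\ell$. Choose $n_0$ with $2n_0\equiv\ell\pmod{p^2}$, and define
\[
 w_p(n_0+j)\coloneqq
 \begin{cases}
 \displaystyle\frac1p\sum_{\alpha=0}^{p-1}e_{p^2}(\alpha j^2)&\text{if }j\bmod p\in\{0,1,\ldots,M\},\\
 0&\text{otherwise}.
 \end{cases}
\]
On its support we write $j=k+pm$ with $0\le k\le M$ and $m\bmod p$, so that
\begin{equation}\label{eq:square}
 j^2\equiv k^2+2pkm\pmod{p^2}.
\end{equation}
For $k=0$ the function equals $1$, and this class contributes $p$ to $\|w_p\|^2$. For $1\le k\le M$,
\[
 \sum_{m\bmod p}|w_p(n_0+k+pm)|^2
 =\frac1{p^2}\sum_{\alpha,\alpha'}e_{p^2}\big((\alpha-\alpha')k^2\big)\sum_{m\bmod p}e_p\big(2(\alpha-\alpha')km\big)=1.
\]
Hence $\|w_p\|^2=p+M$.

Fix $b$. As $p\nmid\ell$, there are $a_0,b_1\in\{0,\ldots,p-1\}$ with $b\equiv\ell a_0+pb_1\pmod{p^2}$. Divide $b_1$ by $\ell$ to get
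\[
 b_1=\ell a_1+\beta,\qquad0\le\beta<\ell,\qquad0\le a_1<p/\ell.
\]
We take $a\coloneqq a_0+pa_1$. Then $b-2an_0\equiv p\beta\pmod{p^2}$. With $n=n_0+j$, we have
\[
 (b+h)n-an^2\equiv\big((b+h)n_0-an_0^2\big)+(h+p\beta)j-aj^2\pmod{p^2}.
\]
Insert the definition of $w_p$, use \eqref{eq:square}, and sum over $m$. This gives
\begin{equation}\label{eq:formula}
 |U_{w_p}(b+h,a)|=\Bigg|\sum_{k=0}^M\ \sum_{\substack{0\le\alpha<p\\ p\,\mid\,h+2k(\alpha-a_0)}}
 e_{p^2}\big((h+p\beta)k+(\alpha-a)k^2\big)\Bigg|.
\end{equation}
For $k=0$ the inner sum equals $p\one_{p\mid h}$. For $1\le k\le M$ it has exactly one term. This proves \eqref{eq:offpeak}.

If $h=0$, that term has $\alpha=a_0$, and \eqref{eq:formula} becomes
\[
 |U_{w_p}(b,a)|=\Big|p+\sum_{k=1}^Me_p(\beta k-a_1k^2)\Big|.
\]
By \eqref{eq:parameters}, both $\beta k/p$ and $a_1k^2/p$ belong to $[0,1/10]$. Each term of the last sum therefore has real part at least $\cos(\pi/5)>4/5$. This proves \eqref{eq:peak}.
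\end{proof}

\section{Proof of Theorem \ref{thm:zoll}}\label{sec:zoll}

Fix a Schwartz function $\chi\ge0$ on $\R$ with $\chi\ge1$ on $[-1,1]$ and $\supp\widehat\chi\subseteq[-1,1]$. Fix also a nonnegative $\psi\in C_c^\infty((1/2,3))$ equal to $1$ on $[1,2]$. For large $N$, let
\[
 J\coloneqq N^{1/(4(d+1)^3)},\qquad B\coloneqq B(0,J)\subseteq\R^d,
\]
and
\[
 W_\kappa(z)\coloneqq(2\pi)^{-d}\int_{\R^d}\chi\big(J(|\xi|-\kappa)\big)e^{iz\cdot\xi}\dd\xi.
\]
The function $W_\kappa$ is real and even. For $\kappa\in[1/2,3]$ and $j\ge0$,
\begin{equation}\label{eq:W}
 |\partial_\kappa^jW_\kappa(z)|\lesssim_jJ^{j-1},\qquad\|W_\kappa\|_{L^2(\R^d)}^2\lesssim J^{-1}.
\end{equation}
We will often use that a kernel on $B\times B$ bounded by $\eta$ has norm $O(\eta J^d)$.

The theorem rests on the following flat estimate. The trivial bound for the operator in it is $O(1)$, and this corresponds to $s>1/2$.

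\begin{proposition}[The model estimate]\label{prop:model}
Let $\tau\colon B\to\R$ be measurable, and let
\[
 K(z,z')\coloneqq\frac1N\sum_k\psi(k/N)W_{k/N}(z-z')\,e\big(-k^2(\tau(z)-\tau(z'))\big).
\]
For every $\epsilon>0$ we have $\|K\|\lesssim J^{-\frac1{2(d+1)}+\epsilon}$ on $L^2(B)$, uniformly in $\tau$.
\end{proposition}

\subsection{Reduction to the model estimate}
We need two results from spectral theory. First, if the geodesics of $\M$ have least period $2\pi$, then there is an integer $\mu$ such that every eigenvalue of $-\Delta$ lies within a bounded distance of a number $(k+\mu/4)^2$ with $k\in\Z$ \cite{W,CdV}. On $\mathbb S^d$ this is immediate from the explicit eigenvalues.

Second, let $E_\lambda(x,y)$ be the kernel of $\one_{[0,\lambda]}(\sqrt{-\Delta})$. In normal coordinates about any point, for small $\rho$ and $|x|,|y|\le\rho$,
\begin{equation}\label{eq:weyl-law}
 E_\lambda(x,y)=(2\pi)^{-d}\int_{|\xi|\le\lambda}e^{i(x-y)\cdot\xi}\dd\xi+O\big((1+\lambda)^{d-1}(1+\rho\lambda)^2\big).
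\end{equation}
This follows from H\"ormander \cite[Theorem~4.4]{H}. His formula has remainder $O((1+\lambda)^{d-1})$, uses the metric at $y$, and has phase $(x-y)\cdot\xi+O(|x-y|^2|\xi|)$. Freezing the metric and linearizing the phase cost $O(\lambda^d\rho+\lambda^{d+1}\rho^2)$.

\begin{proof}[Proof of Theorem \ref{thm:zoll}]
Rescaling the metric only rescales time. By unitarity, \eqref{eq:zoll} on one time interval implies it on every bounded interval. We may thus assume that the period is $\pi/2$. Then each eigenvalue $\lambda^2$ satisfies $|\lambda^2-k^2|\le C$ for some integer $k\ge0$. Assign one such $k$ to each eigenvalue, and let $\Pi_k$ be the projection onto the eigenspaces assigned to $k$. We have
\[
 -\Delta=\sum_kk^2\Pi_k+V,
\]
where $V$ is a bounded function of $\Delta$. If $f$ is a finite sum of eigenfunctions,
\[
 e^{it\Delta}f=\sum_{j\ge0}\frac{(-it)^j}{j!}\sum_ke^{-itk^2}\Pi_kV^jf.
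\]
The operator $V$ is bounded on $H^s$. After summing in $j$ and over dyadic $N$, the estimate \eqref{eq:zoll} will therefore follow from
\begin{equation}\label{eq:dyadic}
 \Big\|\sup_{t\in\R}\Big|\sum_{N\le k<2N}e^{-itk^2}\Pi_kf\Big|\Big\|_2\lesssim N^{\frac12-\delta_d+\epsilon}\|f\|_2.
\end{equation}
For bounded $N$ this is the Cauchy--Schwarz inequality, so let $N$ be large. We linearize the supremum by a measurable function $t(x)$. By duality, \eqref{eq:dyadic} reduces to
\begin{equation}\label{eq:dual}
 \sum_{N\le k<2N}\big\|\Pi_k\big(e^{ik^2t(\cdot)}h\big)\big\|_2^2\lesssim N^{1-2\delta_d+2\epsilon}\|h\|_2^2.
\end{equation}

Put $\rho\coloneqq J/N$, and define $\Xi_k\coloneqq m_k(\sqrt{-\Delta})$, where
\[
 m_k(\lambda)\coloneqq\chi(\rho(\lambda-k))+\chi(\rho(-\lambda-k))
 =\frac1{\pi\rho}\int\widehat\chi(u/\rho)e^{-iuk}\cos(u\lambda)\dd u.
\]
On the range of $\Pi_k$ we have $|\lambda-k|\le\sqrt C$, so $0\le\Pi_k\le\Xi_k$. The left side of \eqref{eq:dual} is then at most $N\langle Th,h\rangle$, where $T$ is the positive operator with kernel
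\[
 T(x,y)\coloneqq\frac1N\sum_k\psi(k/N)\,\Xi_k(x,y)\,e^{-ik^2(t(x)-t(y))}.
\]
By finite speed of propagation, this kernel vanishes when $\operatorname{dist}(x,y)>\rho$.

Using a maximal $\rho$-separated set, partition $\M$ into cells $Y$, each contained in a ball of radius $\rho$ and lying within distance $\rho$ of $O(1)$ other cells. The Cauchy--Schwarz inequality for the form $\langle T\cdot,\cdot\rangle$ gives
\[
 \|T\|\lesssim\max_Y\|\one_YT\one_Y\|.
\]
Take normal coordinates about the center of the ball containing $Y$, and write $x=z/N$ and $y=z'/N$ with $z,z'\in B$. We insert \eqref{eq:weyl-law} into $\Xi_k=-\int_0^\infty m_k'(\lambda)E_\lambda\dd\lambda$. For $N/2\le k\le3N$,
\[
 \int_0^\infty|m_k'(\lambda)|(1+\lambda)^{d-1}(1+\rho\lambda)^2\dd\lambda\lesssim N^{d-1}J^2.
\]
The second summand of $m_k$ contributes $O(N^dJ^{-A})$ to the main term, for every $A$. Hence
\[
 \Xi_k(x,y)=N^d\big(W_{k/N}(z-z')+O(J^2/N)\big).
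\]
The volume element is comparable to $N^{-d}\dd z$. Proposition~\ref{prop:model}, applied with $\tau(z)=t(z/N)/2\pi$, now gives
\[
 \|T\|\lesssim J^{-\frac1{2(d+1)}+\epsilon}+J^{d+2}N^{-1}\lesssim N^{-2\delta_d+\epsilon}.
\]
This proves \eqref{eq:dual}, and hence \eqref{eq:zoll} for finite sums of eigenfunctions. For general $f\in H^s$, the estimate shows that the dyadic partial sums of the eigenfunction expansion converge uniformly in $0\le t\le1$ for almost every $x$. Their limit satisfies \eqref{eq:zoll} and is continuous at $t=0$.
\end{proof}

\subsection{Proof of the model estimate}
When the sum over $k$ is replaced by an integral, the problem becomes Euclidean. We postpone the proof of this case.

\begin{lemma}[Continuous frequencies]\label{lem:euclid}
Let $\sigma\colon B\to\R$ be measurable, and let
\[
 K_\sigma(z,z')\coloneqq\int\psi(\kappa)W_\kappa(z-z')e^{-i\kappa^2(\sigma(z)-\sigma(z'))}\dd\kappa.
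\]
For every $\epsilon>0$ we have $\|K_\sigma\|\lesssim J^{-\frac1{d+1}+\epsilon}$ on $L^2(B)$, uniformly in $\sigma$.
\end{lemma}

\begin{proof}[Proof of Proposition \ref{prop:model}]
Let $P\coloneqq J^{2d+1}$ and $r\coloneqq d^2+1$. Define the major arcs
\[
 \mathfrak M\coloneqq\Big\{\frac aq+\beta\ \Big|\ a\in\Z,\ 1\le q\le P,\ |\beta|\le\frac P{N^2}\Big\}.
\]
Write $K=K^\sharp+K^\flat$, where $K^\sharp$ is the restriction of the kernel to the pairs with $\tau(z)-\tau(z')\in\mathfrak M$. Since $\mathfrak M=-\mathfrak M$, the operator $K^\sharp$ is self-adjoint.

\emph{Step 1. The minor arcs.} Let $\theta\notin\mathfrak M$. By Dirichlet's theorem, there is a reduced fraction $a/q$ with $q\le N^2/P$ and $|\theta-a/q|\le P/(qN^2)$. Necessarily $q>P$. Weyl's inequality \cite[Lemma~2.4]{V} gives, for $N'\le3N$ and every $\eta>0$,
\[
 \Big|\sum_{1\le k\le N'}e(k^2\theta)\Big|\lesssim_\eta N^\eta\Big(\frac{N^2}q+N+q\Big)^{1/2}\lesssim N^{1+\eta}P^{-1/2}.
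\]
By \eqref{eq:W}, the function $\kappa\mapsto\psi(\kappa)W_\kappa(z-z')$ has total variation $O(1)$. Partial summation, with $\eta$ small, yields
\begin{equation}\label{eq:minor}
 |K^\flat(z,z')|\lesssim N^\eta J^{-d-1/2}\lesssim J^{-d-1/3}.
\end{equation}
Thus $K^\flat$ has norm $O(J^{-1/3})$, and so does its restriction to any subset of $B$.

\emph{Step 2. A bounded neighborhood.} Fix $z_0\in B$, and let $X=X(z_0)$ be the set of $z\in B$ for which $\tau(z)-\tau(z_0)$ is a sum of $r$ elements of $\mathfrak M$. We claim that
\begin{equation}\label{eq:local}
 \|\one_XK^\sharp\one_X\|\lesssim J^{-\frac1{d+1}+\epsilon}.
\end{equation}
For $z\in X$ we can write, measurably in $z$,
\[
 \tau(z)=\tau(z_0)+\alpha_z+\beta_z,
\]
where $\alpha_z$ is rational with denominator at most $P^r$ and $|\beta_z|\le rP/N^2$. If $z,z'\in X$, then $\alpha_z-\alpha_{z'}$ has denominator $q\le P^{2r}$. The function
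\[
 \phi(\kappa)\coloneqq\psi(\kappa)W_\kappa(z-z')\,e\big(-\kappa^2N^2(\beta_z-\beta_{z'})\big)
\]
has total variation $O(P)$. On each residue class modulo $q$ we compare a Riemann sum with an integral:
\[
 \frac qN\sum_{k\equiv k_0\ (\mathrm{mod}\ q)}\phi(k/N)=\int\phi+O\Big(\frac{qP}N\Big).
\]
Let $\sigma(z)\coloneqq2\pi N^2\beta_z$ on $X$, extended by zero, so that $\int\phi=K_\sigma(z,z')$. Let $Q$ be a common multiple of all positive integers up to $P^r$. An average over $k\bmod q$ of a $q$-periodic function equals its average over $k\bmod Q$. Hence
\[
 K(z,z')=\frac1Q\sum_{k\bmod Q}e(-k^2\alpha_z)\,K_\sigma(z,z')\,e(k^2\alpha_{z'})+O\Big(\frac{P^{2r+1}}N\Big).
\]
The main term is an average of unitary conjugates of $\one_XK_\sigma\one_X$. Its norm is at most $\|K_\sigma\|$, however large $Q$ may be. The error term has norm $O(J^dP^{2r+1}/N)=O(J^{-1})$, because
\[
 d+1+(2d+1)(2d^2+3)\le4(d+1)^3.
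\]
Lemma~\ref{lem:euclid} and \eqref{eq:minor} now give \eqref{eq:local}.

\emph{Step 3. From neighborhoods to the whole ball.} Put $k_{z_0}\coloneqq K^\sharp(\cdot,z_0)$. By Minkowski's inequality and \eqref{eq:W},
\[
 \|k_{z_0}\|_2^2\le\|K(\cdot,z_0)\|_2^2\lesssim J^{-1}.
\]
Since $0\in\mathfrak M$, the functions $(K^\sharp)^jk_{z_0}$ with $0\le j\le r-1$ all vanish outside $X(z_0)$. Consequently
\[
 (K^\sharp)^{r-1}k_{z_0}=(\one_XK^\sharp\one_X)^{r-1}k_{z_0}.
\]
We use self-adjointness and bound the operator norm of $(K^\sharp)^r$ by its Hilbert--Schmidt norm. With \eqref{eq:local}, this gives
\[
 \|K^\sharp\|^{2r}\le\int_B\|(K^\sharp)^{r-1}k_{z_0}\|_2^2\dd z_0
 \lesssim J^{d-1-\frac{2r-2}{d+1}+2r\epsilon}=J^{-\frac r{d+1}+2r\epsilon}.
\]
The last equality holds because $r=d^2+1$. Taking the $2r$-th root and adding the bound of Step 1 completes the proof.
\end{proof}

It remains to treat continuous frequencies. The localization in time below is of the kind introduced by Lee \cite{Lee}.

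\begin{proof}[Proof of Lemma \ref{lem:euclid}]
For $h\in L^2(B)$,
\begin{equation}\label{eq:form}
 \langle K_\sigma h,h\rangle=(2\pi)^{-d}\iint\psi(\kappa)\chi\big(J(|\xi|-\kappa)\big)
 \Big|\int_Bh(z)e^{-iz\cdot\xi+i\kappa^2\sigma(z)}\dd z\Big|^2\dd\xi\dd\kappa.
\end{equation}
In particular $K_\sigma\ge0$. If $|\sigma(z)-\sigma(z')|\ge J^2$, then integration by parts in $\kappa$ and \eqref{eq:W} show that $K_\sigma(z,z')=O(J^{-A})$ for every $A$. Split $B$ according to the integer part of $\sigma/J^2$. Nonadjacent pieces contribute $O(J^{-A})$ in total, and adjacent pieces are controlled by the diagonal ones through the Cauchy--Schwarz inequality. Adding a constant to $\sigma$ does not change the kernel. So it suffices to bound \eqref{eq:form} when $0\le\sigma<J^2$.

Rescaling \eqref{eq:DZ} by the factor $J$ gives
\[
 \Big\|\sup_{0\le t\le J^2}|e^{it\Delta}u|\Big\|_{L^2(B)}\lesssim J^{\frac d{2(d+1)}+\epsilon}\|u\|_{L^2(\R^d)}
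\]
whenever $\supp\widehat u\subseteq\{|\xi|\le4\}$. By duality,
\begin{equation}\label{eq:DZ-dual}
 \int_{|\xi|\le4}\Big|\int_Bg(z)e^{-iz\cdot\xi+i|\xi|^2\sigma(z)}\dd z\Big|^2\dd\xi\lesssim J^{\frac d{d+1}+2\epsilon}\|g\|_2^2.
\end{equation}
By Plancherel's theorem and the decay of $\chi$, the region $\big||\xi|-\kappa\big|>J^{\epsilon-1}$ contributes $O(J^{-A}\|h\|_2^2)$ to \eqref{eq:form}. In the remaining region $|\xi|\le4$, and we replace the variable $\kappa$ by $\omega\coloneqq\kappa^2-|\xi|^2$. Then $|\omega|\lesssim J^{\epsilon-1}$ and $\dd\kappa\le\dd\omega$. For each $\omega$, apply \eqref{eq:DZ-dual} to $g=he^{i\omega\sigma}$. We conclude that
\[
 \langle K_\sigma h,h\rangle\lesssim J^{\epsilon-1}J^{\frac d{d+1}+2\epsilon}\|h\|_2^2=J^{-\frac1{d+1}+3\epsilon}\|h\|_2^2.
\]
Since $\epsilon>0$ is arbitrary, the lemma follows.
\end{proof}

\section{Supplementary estimates}\label{sec:supp}

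\subsection{Times with a common denominator}
The times in Proposition~\ref{prop:lower} have a common denominator equal to the frequency scale. The next bound shows that such times cannot produce a power loss. For them, the optimal loss lies between $e^{cL(N)}$ and the expression below.

\begin{proposition}\label{prop:upper}
For $q\ge3$ and $f\in L^2(\T)$,
\[
 \Big\|\max_{1\le a\le q}|e^{2\pi ia\Delta/q}f|\Big\|_2
 \lesssim q^{1/4}\exp\Big(C\frac{(\log q)^{1/2}}{\log\log q}\Big)\|f\|_2.
\]
\end{proposition}

\begin{proof}
Let $\gamma_a(h)\coloneqq q^{-1}\sum_{n\bmod q}e_q(hn-an^2)$. Testing on exponentials shows that
\[
 e^{2\pi ia\Delta/q}f\Big(x+\frac{2\pi b}q\Big)=\sum_{b'\bmod q}\gamma_a(b-b')f\Big(x+\frac{2\pi b'}q\Big).
\]
It is therefore enough to bound the matrix $\Gamma(b,b')\coloneqq\gamma_{a(b)}(b-b')$ on $\ell^2(\Z/q\Z)$ for an arbitrary function $a(b)$. The entries of $\Gamma\Gamma^*$ are $\gamma_{a(b)-a(b')}(b-b')$. The normalized Gauss sum $\gamma_a(h)$ vanishes unless $\gcd(a,q)$ divides $h$, and $|\gamma_a(h)|^2\le2\gcd(a,q)/q$. Schur's test gives
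\[
 \|\Gamma\|^2\le\sum_{h\bmod q}\Big(\frac{2\gcd(h,q)}q\Big)^{1/2}
 \le\sqrt{2q}\sum_{l\mid q}l^{-1/2}\le\sqrt{2q}\exp\Big(C\sum_{p\mid q}p^{-1/2}\Big).
\]
The primes $p\le\log q$ contribute $O((\log q)^{1/2}/\log\log q)$ to the last sum. So do the larger prime divisors, of which there are at most $\log q/\log\log q$.
\end{proof}

\subsection{The cubic equation}
The divergence persists for a nonlinear flow.

\begin{corollary}
Let $f$ and $t_j$ be as in Theorem~\ref{thm:circle}, and let $u$ be the solution of $i\partial_tu+\partial_x^2u+|u|^2u=0$ on $\T$ with $u(0)=f$. Then each $u(t_j,\cdot)$ is continuous, and $\limsup_j|u(t_j,x)|=\infty$ for every $x\in\T$.
\end{corollary}

\begin{proof}
Erdo\u gan--Tzirakis \cite{ET} proved the following smoothing property. If $f\in H^s(\T)$ with $s>0$, and $a<\min(2s,1/2)$, then $u(t)-e^{i\nu t}e^{it\Delta}f$ belongs to $C(\R;H^{s+a}(\T))$ for a real constant $\nu$ depending on $\|f\|_2$. Take $s=1/4$ and $a=1/3$. By Sobolev embedding, this difference is continuous and bounded on $[0,1]\times\T$, and continuous in $x$ at every time. Theorem~\ref{thm:circle} gives the conclusion.
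\end{proof}

\end{document}
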